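\documentclass[fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[leqno]{amsmath}
\usepackage{enumerate,amsthm,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\claim}[2]{\begin{equation}\label{#1}\parbox{0.85\textwidth}{\emph{#2}}\end{equation}}

\title{Four-coloring $H$-free graphs.\\ The complete classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every graph $H$, the complexity of the \textsc{$4$-coloring problem} for graphs with no induced copy of $H$. The problem can be solved in polynomial time if $H$ is an induced subgraph of $rP_4$, $P_6+rP_2$ or $P_5+P_3+rP_1$ for some $r$, and it is $NP$-complete otherwise. The same classification holds for \textsc{$4$-precoloring extension}, and it holds for \textsc{$4$-list coloring} after $P_6+rP_2$ is replaced by $P_5+rP_2$.

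For connected $H$, the classification was finished by Chudnovsky, Spirkl and Zhong with their algorithm for $P_6$-free graphs. Our proof does not use that algorithm.
\end{abstract}

\section{Introduction}\label{sec:intro}

Our graphs are finite and have no loops or parallel edges, and $[k]$ stands for $\{1,\dots,k\}$. A \emph{$k$-list assignment} for a graph $G$ gives each vertex $v$ a list $L(v)\subseteq[k]$. A \emph{coloring} of $(G,L)$ chooses a color from each list so that adjacent vertices get different colors, and $(G,L)$ is \emph{colorable} if it has a coloring. The \textsc{$k$-list coloring problem} asks whether a given pair is colorable. Allowing only lists of size $1$ or $k$ gives the \textsc{$k$-precoloring extension problem}, and allowing only the list $[k]$ gives the \textsc{$k$-coloring problem}.

A graph \emph{contains} $H$ if it has an induced subgraph isomorphic to $H$, and otherwise it is \emph{$H$-free}. We write $P_t$ for the $t$-vertex path, $H_1+H_2$ for a disjoint union, and $rH$ for the disjoint union of $r$ copies of $H$. A \emph{linear forest} is a disjoint union of paths. A central aim in this area is to find out, for each $H$, how hard it is to color $H$-free graphs. Only linear forests need to be considered:

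\begin{theorem}[\cite{ehk,holyer,lg}]\label{forest}
If $k\geq3$ and $H$ is not a linear forest, then \textsc{$k$-coloring} is $NP$-complete for $H$-free graphs.
\end{theorem}

For linear forests, the results closest to ours are these.

\begin{theorem}[\cite{chs,cgkp,hoang}]\label{P5}
For all $k$ and $r$, \textsc{$k$-list coloring} has a polynomial-time algorithm for $(P_5+rP_1)$-free graphs and for $rP_3$-free graphs.
\end{theorem}

\begin{theorem}[\cite{chsz}]\label{three}
For all $r$, \textsc{$3$-list coloring} has a polynomial-time algorithm for $(P_6+rP_3)$-free graphs.
\end{theorem}

\begin{theorem}[\cite{gps,huang}]\label{oldhard}
\textsc{$4$-list coloring} is $NP$-complete for $P_6$-free graphs, and \textsc{$4$-coloring} is $NP$-complete for $P_7$-free graphs.
\end{theorem}

\begin{theorem}[\cite{csz1,csz2}]\label{csz}
\textsc{$4$-precoloring extension} has a polynomial-time algorithm for $P_6$-free graphs.
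\end{theorem}

With Theorem~\ref{csz}, Chudnovsky, Spirkl and Zhong settled the last connected $H$ for four colors. With more colors, classifications covering all $H$ have since been found. Hajebi, Li and Spirkl \cite{hls} and Chudnovsky, Hajebi and Spirkl \cite{chs} gave one for \textsc{$k$-list coloring} with $k\geq5$. A recent hardness result of Rz\k{a}\.zewski \cite{rz} for $(P_4+P_2)$-free graphs yields one for \textsc{$k$-coloring} with $k\geq6$. For four colors, the theorems above leave infinitely many disconnected graphs undecided, the smallest being $P_4+P_2$. We decide all of them.

\begin{theorem}\label{main}
Let $H$ be a graph. If $H$ is an induced subgraph of
\[ rP_4,\qquad P_6+rP_2\qquad\text{or}\qquad P_5+P_3+rP_1 \]
for some $r$, then \textsc{$4$-coloring} and \textsc{$4$-precoloring extension} can be solved in polynomial time for $H$-free graphs. Otherwise both are $NP$-complete for $H$-free graphs.
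\end{theorem}

\begin{theorem}\label{mainlist}
Let $H$ be a graph. If $H$ is an induced subgraph of
\[ rP_4,\qquad P_5+rP_2\qquad\text{or}\qquad P_5+P_3+rP_1 \]
for some $r$, then \textsc{$4$-list coloring} can be solved in polynomial time for $H$-free graphs. Otherwise it is $NP$-complete for $H$-free graphs.
\end{theorem}

We need some notation. Paths in a graph are always induced. The subgraph induced on $W$ is $G|W$, and we often identify it with $W$. The set of vertices outside $W$ with a neighbor in $W$ is $N(W)$, and $N[W]=W\cup N(W)$. Two disjoint sets are \emph{complete} to each other if all edges between them are present, and \emph{anticomplete} if none is. A vertex outside $W$ that is neither complete nor anticomplete to $W$ is \emph{mixed} on $W$. If $W$ is connected, such a vertex is mixed on an edge of $W$. A \emph{module} is a set on which no vertex is mixed, and an \emph{anticomponent} is a component of the complement.

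From now on the colors are $1,2,3,4$. Given $(G,L)$, let $V_i$ be the set of vertices with $i$ in their list. Let $X$ be the set of vertices with lists of size two, let $Y$ be the set of those with larger lists, and let $U=X\cup Y$. For $|A|=2$, the set of vertices with list $A$ is $X_A$; we abbreviate $\{1,2\}$ to $12$, and so on. The \emph{class} of $x\in X$ is the partition $\{L(x),[4]\setminus L(x)\}$. An edge is \emph{active} if the lists of its ends meet. Thus two vertices of $U$ with disjoint lists lie in $X$ and have the same class. We use freely that lists of size at most two can be handled by 2-SAT \cite{edwards}, and that a decision algorithm for list coloring finds a coloring by fixing one vertex at a time.

Theorems~\ref{main} and~\ref{mainlist} have an algorithmic part and a hardness part.

\begin{theorem}\label{algorithms}
Let $r\geq1$ and let $H$ be one of $rP_4$, $P_6+rP_2$, $P_5+rP_2$ and $P_5+P_3+rP_1$. The following task can be carried out in polynomial time.

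\medskip\noindent{\bf Input:} An $H$-free graph $G$ and a $4$-list assignment $L$, where every list has size $1$ or $4$ if $H=P_6+rP_2$.

\medskip\noindent{\bf Output:} A decision whether $(G,L)$ is colorable.
\end{theorem}

\begin{theorem}\label{hard}
\textsc{$4$-coloring} is $NP$-complete for graphs that are both $(P_6+P_3)$-free and $(P_5+P_3+P_2)$-free. It is also $NP$-complete for $(P_5+P_4)$-free graphs.
\end{theorem}

Let us sketch the proofs. An inactive edge does not constrain a coloring, but it can destroy copies of $H$, and the boundary in Theorem~\ref{main} is determined by how much such edges can achieve. All our algorithms begin by reducing to ``generic'' instances. In these, every small configuration occurs many times, and different occurrences are joined only by inactive edges. If $H=rP_4$, then a generic instance has no $P_4$ with pairwise intersecting lists. We show that three colorings can then be merged into one, which leads to a dynamic program. In the other cases we show that the vertices with large lists lie in modules or cliques whose neighbors all have the same class, and we finish with 2-SAT. The exponents in the running times are large, and we do not estimate them.

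Several ideas come from earlier work. A transversal theorem for hypergraphs is used to shrink lists in \cite{hls}, and VC-dimension is used to separate cliques from stable sets in \cite{blt}. Quasi-polynomial ways of passing from a disconnected forbidden graph to its components appear in \cite{glmn,gl,nr}. The link between majority operations and pairwise conditions goes back to Baker and Pixley \cite{bp}. In Section~\ref{sec:heavy}, our chains resemble those of \cite{ckos}, while the replacement of modules and the choice of 2-SAT variables are adapted from the companion triples and the last step of \cite{csz1}. Joining vertices with disjoint lists is a standard device in hardness proofs \cite{cgkp,gps,rz}.

Section~\ref{sec:generic} gives the reduction to generic instances. Sections~\ref{sec:majority}, \ref{sec:heavy} and~\ref{sec:hubs} color generic instances for the graphs $H$ of Theorem~\ref{algorithms}. Theorem~\ref{hard} is proved in Section~\ref{sec:wires}, and Section~\ref{sec:complete} puts the parts together.

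\section{From Colorable to Generic}\label{sec:generic}

Fix a linear forest $H$. Every $H$-free graph is $P_t$-free for $t=2|V(H)|$.

To \emph{update} $(G,L)$ is to repeat the following as long as possible: take an active edge with an end whose list is a single color, and delete that color from the list of the other end. An \emph{instance} is a pair $(G,L)$ such that $G$ is $H$-free and $K_5$-free, no list is empty, and every active edge has both ends in $U$. It is \emph{witnessed} if for every $u\in U$ and every color $i\notin L(u)$, some neighbor of $u$ has list $\{i\}$. It is \emph{linked} if $U\ne\emptyset$ and the active edges form a connected graph on $U$.

For each component $U'$ of the graph of active edges on $U$, the linked instance induced on $U'\cup(V(G)\setminus U)$ is a \emph{piece} of $(G,L)$. An instance is colorable if and only if all its pieces are, and the pieces of a witnessed instance are witnessed.

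A \emph{copy} of $F\subseteq V(G)$ is an isomorphism $\phi$ from $G|F$ to an induced subgraph of $G$ such that $L(x)\subseteq L(\phi(x))$ for all $x\in F$. Fix an integer $m$ and a coloring $c$. An \emph{array} for $F$ is a sequence of copies $x\mapsto x^a$, for $a\in[m]$, such that:
\begin{enumerate}[(A)]
\item for $x,y\in F$, either $x^a$ is non-adjacent to $y^b$ for all $a<b$, or $x^a$ is adjacent to $y^b$ for all $a<b$ and $L(x)\cap L(y)=\emptyset$;
\item if $x\in F\cap U$, then $x^a$ belongs only to the $a$th copy; and
\item for every $z\in V(G)$ there is $a\in[m]$ such that $z$ is adjacent to no $x^a$ with $c(z)\in L(x)$.
\end{enumerate}
An array for $F$ restricts to an array for each subset of $F$. An instance is \emph{$(h,m)$-generic} if it has a coloring $c$ for which every set of at most $h$ vertices has an array.

We will show that it suffices to color linked generic instances. The tool is the $(p,q)$-theorem of Matou\v{s}ek.

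\begin{theorem}[\cite{matousek}]\label{pq}
Let $\mathcal F$ be a possibly infinite family of non-empty sets, such that the maximum number of non-empty cells in the Venn diagram of $n$ members is $o(n^q)$. For every $p\geq q$ there is $N$ with the following property. If $\mathcal G\subseteq\mathcal F$ is finite, and among any $p$ members of $\mathcal G$ some $q$ have a common element, then some set of size at most $N$ meets every member of $\mathcal G$.
\end{theorem}

\begin{lemma}\label{vc}
For every $s$ there is $q$ such that for every $p\geq q$ there is $N$ with the following property. Let $G$ be $H$-free and $K_5$-free. Let $\mathcal Q$ and $\mathcal M$ be sets of sequences of at most $s$ vertices, each carrying one of $s$ labels. Let ``$\mu$ hits $Q$'' be a relation that depends only on the two labels and on which terms of $\mu\in\mathcal M$ are equal or adjacent to which terms of $Q\in\mathcal Q$. Assume that every $Q$ is hit. Then either
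\begin{itemize}
\item at most $N$ members of $\mathcal M$ together hit all of $\mathcal Q$; or
\item there are $p$ members of $\mathcal Q$ such that each member of $\mathcal M$ hits fewer than $q$ of them.
\end{itemize}
\end{lemma}

\begin{proof}
We first bound the VC-dimension of the neighborhoods in $G$. By Ramsey's theorem, a large shattered set includes a large stable set $\{w_1,\dots,w_n\}$. For $a<b$, let $v_{ab}$ be adjacent to $w_a,w_b$ and to no other vertex of this set. By Ramsey's theorem again, we may assume that the adjacency of $v_{ab},v_{cd}$ is the same for all $a<b<c<d$, and that of $v_{ab},v_{bc}$ is the same for all $a<b<c$. Pairs of the first kind are non-adjacent because $G$ is $K_5$-free. Hence one of $v_{12}-v_{23}-v_{34}-\cdots$ and $w_1-v_{12}-w_2-v_{23}-\cdots$ is a long path, a contradiction.

By the Sauer--Shelah lemma \cite{sauer}, the neighborhoods have polynomially many traces on any set of vertices. Associate with each $Q$ the set of members of $\mathcal M$ that hit it. Then the Venn diagram of any $n$ of these sets has $O(n^d)$ non-empty cells, with constants depending only on $H$ and $s$. The same is true of the disjoint union of all the set systems that arise in this way. Theorem~\ref{pq}, applied to this union, gives the lemma.
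\end{proof}

We shrink the lists of an instance by two kinds of \emph{moves}. The integer $q$ is chosen in Lemma~\ref{array}.
\begin{itemize}
\item The move $(z,i)$, where $z\in U$ and $i\in L(z)$, changes the list of $z$ to $\{i\}$. It \emph{hits} $z$ and the neighbors of $z$ in $V_i$.
\item The move $(T,A,i)$, where $T$ is a sequence of $q$ vertices, $i\in A$ and $|A|\geq2$, changes to $\{i\}$ the list of each vertex that has list $A$ and is adjacent to all terms of $T$. It \emph{hits} these vertices.
\end{itemize}
A move \emph{agrees} with a coloring $c$ if $c$ gives color $i$ to every vertex whose list the move changes. It \emph{hits} a copy if it hits a vertex of that copy. To make a set of moves, we make them simultaneously and then update. If they all agree with $c$, then the result is an instance, $c$ is a coloring of it, and every vertex that was hit has a smaller list. An instance obtained by moves from a witnessed instance is witnessed.

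\begin{lemma}\label{array}
For every $h$ there is $q$ such that for every sufficiently large $m$ there is $N$ with the following property. Let $c$ be a coloring of an instance, and let $F$ be a set of at most $h$ vertices. Then either $F$ has an array, or there are at most $N$ moves that agree with $c$ and together hit every copy of $F$.
\end{lemma}

\begin{proof}
If $F\cap U=\emptyset$, then the identity repeated $m$ times is an array. So assume that $F$ meets $U$, and consider only moves that agree with $c$. Every copy is hit by a move of the first kind. Label a copy by the lists of its vertices, and a move by its kind and by $i$ and $A$. Then Lemma~\ref{vc} applies. Let $q$ be the number it gives for moves of the first kind. Having fixed $q$, let $q'$ be the number it gives for all moves. Let $m\geq q+q'$, and let $p$ be large in terms of $h$ and $m$. Let $N_1$ be the bound for $p$ and moves of the first kind, and let $N$ be the bound for $p'=N_1q'+q'$ and all moves.

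Suppose that no $N$ moves hit every copy. Then there are $p'$ copies such that each move hits fewer than $q'$ of them. No $N_1$ moves hit all of these, so among them are $p$ copies such that each move of the first kind hits fewer than $q$. By Ramsey's theorem we can choose $m$ of these copies so that the list $L'(x)$ of $x^a$ does not depend on $a$, and equality and adjacency of $x^a,y^b$ are the same for all $a<b$.

If (B) fails, then one vertex of $U$ lies in all $m$ copies. If (C) fails at $z$, then $z\in U$. In both cases a move of the first kind hits all $m$ copies, which is impossible.

Suppose that (A) fails for $x,y$. Then $L'(x)$ meets $L'(y)$, so both have size at least two. By exchanging $x,y$ and reversing the order of the copies if necessary, we may assume that $|L'(x)|\geq|L'(y)|$ and that $x^a$ is adjacent to $y^b$ for all $a<b$. Since there are only four colors, $|L'(y)\setminus L'(x)|\leq1$. Let $T=(x^1,\dots,x^q)$. Every $v\in U$ adjacent to all terms of $T$ has $c(v)\notin L'(x)$, since otherwise $(v,c(v))$ hits $q$ copies. Taking $v=y^m$ shows that $L'(y)\setminus L'(x)=\{i\}$ for some $i$. It follows that $(T,L'(y),i)$ agrees with $c$. This move hits the last $m-q\geq q'$ copies, a contradiction. So the $m$ copies form an array.
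\end{proof}

Here is the reduction.

\begin{theorem}\label{generic}
Fix $h$, and let $m$ be sufficiently large. If a coloring of every linked $(h,m)$-generic instance can be found in polynomial time, then colorability of instances can be decided in polynomial time. The statement remains true when only witnessed instances are considered in both places.
\end{theorem}

\begin{proof}
Let $\mathcal A_0$ run the given algorithm up to its time bound and accept if it returns a valid coloring. For $j\geq1$, let $\mathcal A_j$ accept a linked instance if $\mathcal A_0$ does, or if some set of at most $N$ moves produces an instance all of whose pieces are accepted by $\mathcal A_{j-1}$. For fixed $j$, this algorithm runs in polynomial time and accepts only colorable instances.

A \emph{pattern} is a graph with at most $h$ vertices and with a list assignment, taken up to isomorphism. Its copies in an instance are defined as before. Its \emph{weight} is the maximum, over its copies, of the sum of the list sizes in the copy, and is zero if there is no copy. The weight of an instance is the sum of the weights of all patterns, and so is at most a constant $d$. No weight increases when we shrink lists or delete vertices.

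We show by induction that $\mathcal A_j$ accepts every colorable linked instance of weight at most $j$. No linked instance has weight zero. If the instance is generic, then $\mathcal A_0$ accepts it. Otherwise take a coloring $c$ and a set $F$ with no array, and make the moves of Lemma~\ref{array}. The weight of the pattern of $F$ drops. Hence every resulting piece is colorable and has weight at most $j-1$, as required. It now suffices to run $\mathcal A_d$ on each piece of the input.
\end{proof}

Given an array for $F\subseteq U$, call $x\in F$ \emph{heavy} if some $x^a$ has a neighbor in another copy, and \emph{light} otherwise. By (A), an edge between different copies joins copies of two heavy vertices with complementary lists of size two. We use three consequences throughout.
\begin{itemize}
\item Every vertex of $F\cap Y$ is light.
\item If all vertices of $F$ are light, and in particular if their lists pairwise meet, then $G|U$ contains $m(G|F)$.
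\item If $x$ is heavy, then some vertex is adjacent to all of $x^2,\dots,x^{m-1}$ and is the first or last copy of a heavy vertex in the class of $x$. We call it an \emph{apex} for $x$.
\end{itemize}

\section{Majority colorings}\label{sec:majority}

This section treats $H=rP_4$. Call $(G,L)$ \emph{shallow} if $G|(Y\cup V_i)$ is $P_4$-free for every color $i$. This property survives deleting vertices and shrinking lists.

Let $(G,L)$ be shallow. The \emph{block} of a component $C$ of $G|Y$ consists of $C$ and the vertices of $N(C)$ that have no neighbor in $Y\setminus C$. The set $K$ of vertices in no block is the \emph{skeleton}. Note that $N[C]$ is disjoint from all other blocks.

\begin{lemma}\label{blocks}
Let $C$ be a component of $G|Y$ with block $B$, and let $i$ be a color. Put $N_i=N[C]\cap V_i$, $B_i=B\cap V_i$ and $O_i=(Y\cup V_i)\setminus N[C]$.
\begin{enumerate}[(a)]
\item If $v\in O_i$ is adjacent to $x\in N_i$, then $x\notin C$ and $x$ is complete to $C\cup(N_i\setminus N(v))$.
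\item The sets $N(v)\cap N_i$, for $v\in O_i$, are nested.
\item Every $z\in N_i\cap K$ is complete to $B_i$, and is adjacent to each $v\in O_i$ that has a neighbor in $B_i$.
\item If $v\in O_i$ has a neighbor in $B_i$, then $v\notin N[Y]$. In particular, no active edge joins two blocks.
\item The sets $N(z)\cap B_i$, for $z\in K\cap V_i$, are nested, and no such $z$ is mixed on a stable subset of $B_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $x\in N(C)$. If $x$ is mixed on an edge of $C$, then this edge forms a $P_4$ with $x$ and $v$. So $x$ is complete to $C$. If $x'\in N_i\setminus N(v)$ is non-adjacent to $x$, then $v-x-y-x'$ is a $P_4$ for a neighbor $y\in C$ of $x'$.

(b) Otherwise there are $x,x'\in N_i$ and $v,v'\in O_i$ with $x\in N(v)\setminus N(v')$ and $x'\in N(v')\setminus N(v)$. By (a), $x$ is adjacent to $x'$. For $y\in C$, one of $v-x-x'-v'$ and $y-x-v-v'$ is a $P_4$.

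(c) The vertex $z$ has a neighbor $y'\in Y\setminus C$, and $y'$ is anticomplete to $B$. Apply (a) to $y'$, and (b) to $y'$ and $v$.

(d) Let $x\in B_i$ be adjacent to $v$. By the definition of $B$, $v\notin Y$. If $v$ has a neighbor $y'\in Y$, then $y-x-v-y'$ is a $P_4$ for $y\in C$.

Finally, (e) follows from (a), (b) and (c).
\end{proof}

For $z\in K\cap V_i$ we define a set $[z]_i$. If $z\notin N[Y]$, let $[z]_i=\{z\}$. If $z\in N(C)$, let $[z]_i$ be the anticomponent of $G|N_i$ containing $z$. By Lemma~\ref{blocks}(a), no vertex of $O_i$ is mixed on this set. So it is included in $N(C')$ whenever $z\in N(C')$. Consequently it lies in $K$ and does not depend on the choice of $C$. By (c) and (d), a vertex of $V_i$ that lies in a block and is adjacent to $z$ is complete to $[z]_i$.

\begin{lemma}\label{helly}
Let $(G,L)$ be shallow, let $Z\subseteq V(G)$ be anticomplete to $Y\setminus Z$, and let $f$ be a coloring of $(G|Z,L)$. Suppose that for every $Z'\subseteq Z$ with $|Z'|\leq2$, the restriction of $f$ to $Z'$ extends to a coloring of $G\setminus(Z\setminus Z')$. Then $f$ extends to a coloring of $G$.
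\end{lemma}

\begin{proof}
We use induction on $|Z|$, and may assume that there are distinct $p_1,p_2,p_3\in Z$. For $t\in[3]$, there is a coloring $c_t$ of $G\setminus\{p_t\}$ that agrees with $f$. Replace each list by the set of colors that the vertex receives in $c_1,c_2,c_3$. All notation now refers to these lists; in particular $Z\cap N[Y]=\emptyset$. Every vertex outside $Y$ has a \emph{majority color}, which it receives at least twice. Adjacent vertices have different majority colors, and on $Z$ the majority colors are given by $f$.

We build a coloring $d$, starting with the majority colors on $K$ and adding one block at a time. We may recolor vertices of $K$, but we maintain the following.

\claim{inv}{Every vertex outside $N[Y]$ has its majority color. If $z\in K$, $d(z)=i$, and $z$ has a neighbor in $V_i$ that lies in an uncolored block, then at least two of $c_1,c_2,c_3$ use color $i$ on $[z]_i$.}

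Let $B$ be an uncolored block, and use the notation of Lemma~\ref{blocks}. Say that $c_t$ has an \emph{$i$-conflict} if $c_t(x)=d(z)=i$ for some adjacent $x\in B$ and $z\in K$. In that case $x$ is complete to $[z]_i$, and so $c_t$ does not use $i$ on $[z]_i$.

\claim{one}{For each color $i$, at most one of $c_1,c_2,c_3$ has an $i$-conflict.}

If two of them do, then by Lemma~\ref{blocks}(e) they do so with the same $z$, contrary to \eqref{inv}. Thus \eqref{one} holds.

\bigskip

If some $c_t$ has no conflict, we color $B$ by $c_t$. So, after renaming the colors, we may assume that each $c_t$ has a $t$-conflict, given by $x_t\in B$ and $z_t\in K$. For distinct $s,t\in[3]$, the coloring $c_s$ then has no $t$-conflict and uses color $t$ on $[z_t]_t$.

\claim{notwice}{There are no $x\in B$ and distinct $s,t\in[3]$ with $c_t(x)=c_s(x)=t$.}

Otherwise $\{x,x_t\}$ is stable, so $x$ is adjacent to $z_t$ by Lemma~\ref{blocks}(e), and $c_s$ has a $t$-conflict. Thus \eqref{notwice} holds.

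\claim{four}{If $z_t\notin N(C)$, then $x_t$ is complete to $C$, and $c_s(x_t)=4$ for both $s\in[3]\setminus\{t\}$.}

By Lemma~\ref{blocks}(a), $x_t$ is complete to $C$ and has a majority color $j$. By \eqref{notwice}, $j\ne t$, so $c_s(x_t)=j$ for both $s\neq t$. By \eqref{notwice} again, $j$ is neither of these two indices. Thus \eqref{four} holds.

\bigskip

Suppose that two of $z_1,z_2,z_3$ lie outside $N(C)$, say $z_1$ and $z_2$. Since $c_1(x_1)=1$ and $c_1(x_2)=4$, the coloring $c_1$ uses only $2$ and $3$ on $C$. Color $C$ by $c_1$, and give the vertices of $B\setminus C$ their majority colors. By \eqref{one}, no edge between $B$ and $K$ is monochromatic. If $x\in B\setminus C$ and a neighbor in $C$ both get color $t\in\{2,3\}$, then $c_1(x)\ne t$, and so $c_2(x)=c_3(x)=t$, contrary to \eqref{notwice}. We have therefore extended $d$ to $B$.

So we may assume that $z_2,z_3\in N(C)$. We will recolor all of $N[C]$ by one $c_t$. Call a color $i$ \emph{safe for $t$} if afterwards no edge has both ends colored $i$, and \eqref{inv} holds for the vertices colored $i$.

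\claim{safe}{If $i\in[3]$ and $z_i\in N(C)$, then $i$ is safe for every $t$.}

A vertex $v\notin N[C]$ with $d(v)=i$ is non-adjacent to $z_i$. Hence it is anticomplete to $[z_i]_i$, and also to $B_i$ by Lemma~\ref{blocks}(c). If $t=i$, then $c_t(x_i)=i$, and by Lemma~\ref{blocks}(c) the vertices of $N[C]$ that get color $i$ all lie in $B$. If $t\ne i$, then $c_t$ uses $i$ on the anticomponent $[z_i]_i$ of $G|N_i$, and so nowhere else in $N[C]$. Two of the colorings use $i$ on this set. Thus \eqref{safe} holds.

\bigskip

Suppose that $z_1\notin N(C)$, and take $t=2$. By Lemma~\ref{blocks}(d), $[z_1]_1=\{z_1\}$, so $c_2(z_1)=1$. Also $c_2(x_1)=4$. By Lemma~\ref{blocks}(c), $c_2$ uses neither $1$ nor $4$ on $N(C)\cap K$. We know that $c_2$ has no $1$-conflict. If it had a $4$-conflict with $z\in K$, then $z$ would be adjacent to $x_1$ by Lemma~\ref{blocks}(e), and $c_3$ would have one too, contrary to \eqref{one}. Hence all four colors are safe for $2$.

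Finally, suppose that $z_1\in N(C)$. Only color $4$ remains to be checked. Let $D_t$ be the set of vertices of $O_4$ with a neighbor in $N[C]$ that $c_t$ colors $4$. These three sets are nested, by Lemma~\ref{blocks}(b). Choose $t$ with $D_t$ smallest. A vertex of $D_t$ has a neighbor of color $4$ in each of $c_1,c_2,c_3$, so it is not in $V_4$. The vertices of $N[C]$ that get color $4$ therefore have no neighbor in $V_4\setminus N[C]$, and $4$ is safe for $t$.

In every case we have colored $B$ and kept \eqref{inv}. When all blocks are colored, $d$ extends $f$.
\end{proof}

\begin{theorem}\label{shallow}
Colorability of shallow pairs can be decided in polynomial time. Consequently, if $H=rP_4$, $h\geq4$ and $m\geq r$, then every $(h,m)$-generic instance can be colored in polynomial time.
\end{theorem}

\begin{proof}
We use induction on the clique number of $G|Y$, which we may assume is at most four. If $Y=\emptyset$, we use 2-SAT.

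First, we can test a single block with any smaller lists. Let $C$ be its component of $G|Y$. If $|C|=1$, try each color for $C$. Otherwise $C$ is connected and $P_4$-free, so it splits into two non-empty sets that are complete to each other \cite{seinsche}. Try each way of dividing the colors between them. At most one of the two sets keeps lists of size at least three, so the inductive hypothesis applies.

Let the blocks be $B^1,\dots,B^n$, and let $W_j=K\cup B^1\cup\dots\cup B^j$. A coloring $f$ of a set $Z\subseteq V(G)\setminus W_j$ is \emph{$j$-good} if it extends to $W_j\cup Z$. Since $Z$ is anticomplete to $Y\cap W_j$, Lemma~\ref{helly} shows that $f$ is $j$-good if and only if its restrictions to at most two vertices are. For $j=0,\dots,n$ in turn, we list the $j$-good colorings of at most two vertices. For $j=0$ this is 2-SAT.

For $j\geq1$, we claim that $f$ is $j$-good if and only if there is a coloring $f'$ of a subset of $B^j$, using no color twice, such that
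\begin{itemize}
\item $f\cup f'$ is $(j-1)$-good; and
\item $f'$ extends to a coloring of $B^j$ that uses no further colors.
\end{itemize}
Given an extension of $f$, we obtain $f'$ by choosing one vertex of each color used on $B^j$. Conversely, the two colorings in the bullets fit together by Lemma~\ref{blocks}(d) and (e). There are polynomially many choices of $f'$, and both conditions can be tested. The pair $(G,L)$ is colorable if and only if the empty coloring is $n$-good.

For the second statement, the lists in $Y\cup(V_i\cap U)$ pairwise meet. A $P_4$ in this set would give $mP_4$, so $(G|U,L)$ is shallow.
\end{proof}

\section{Light and heavy vertices}\label{sec:heavy}

In this section $H$ is $P_6+rP_2$ or $P_5+rP_2$, and $(G,L)$ is a linked $(h,m)$-generic instance, which is witnessed if $H=P_6+rP_2$. We assume that $m\geq r+4$. ``Bounded'' means bounded by an absolute constant, and $h$ exceeds the sizes of the bounded sets below. All arrays refer to one coloring $c$ as in the definition of a generic instance. Modules and the sets $N(W)$ are taken in $G|U$. Note that $G|U$ has no $P_6$ whose lists pairwise meet.

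\begin{lemma}\label{mixed}
Consider an array for $F\subseteq U$, and a path $u-v-w$ in $F$ with $u$ heavy. Assume that $vw$ is active or has a light end. Then one of $v,w$ is heavy and in the class of $u$.
\end{lemma}

\begin{proof}
Suppose not. Then there are no edges between different copies of $\{u,v,w\}$, and an apex $s$ for $u$ is non-adjacent to $v^a$ and $w^a$ for $1<a<m$. The path $w^2-v^2-u^2-s-u^3-v^3$ and the edges $v^aw^a$ for $4\leq a\leq r+3$ form $P_6+rP_2$, a contradiction.
\end{proof}

Suppose that $|U|\geq2$ and that the complement of $G|U$ is connected. By a theorem of Gallai \cite{gallai}, the maximal modules different from $U$ then partition $U$. We call them \emph{parts}, and call an edge between two parts a \emph{cross edge}. If, in addition, every color $i$ has a cross edge with both ends in $V_i$, we say that the instance is \emph{regular}.

\begin{lemma}\label{cross}
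In a regular instance, each cross edge $e$ lies in a bounded set $F_e\subseteq U$ such that, in every array for a set $F$ with $F_e\subseteq F\subseteq U$, some end of $e$ is heavy.
\end{lemma}

\begin{proof}
A \emph{chain from $e$} is a subset of $U$ that can be ordered, starting with the ends of $e$, so that each later vertex is mixed on an edge between two earlier ones. Chains are connected, and a union of chains from $e$ is a chain from $e$. By Lemma~\ref{mixed}, if both ends of $e$ are light, then so is every vertex of a chain from $e$ included in $F$.

Let $M_0$ consist of the ends of $e$, and obtain $M_{j+1}$ from $M_j$ by adding all vertices of $U$ mixed on $M_j$. Each $M_j$ is connected, and by induction each vertex of $M_{15}$ lies in a bounded chain from $e$. Since $e$ is a cross edge, the sets $M_j$ grow strictly until they reach $U$.

\claim{layers}{Either $M_{15}=U$ or $M_{15}$ contains a $P_6$.}

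Suppose that $M_{15}\ne U$. The clique numbers of $M_0,M_5,M_{10},M_{15}$ lie in $\{2,3,4\}$, so $M_j$ and $M_{j+5}$ have the same clique number for some $j\leq 10$. Then no vertex of $M_{j+5}$ is complete to $M_j$. Hence for $j\leq l\leq j+4$, every neighbor of $M_l$ in $M_{j+5}$ lies in $M_{l+1}$. In $G|M_{j+5}$, a vertex outside $M_{j+4}$ is thus at distance at least five from $M_j$. This gives \eqref{layers}.

\bigskip

If $M_{15}$ contains a $P_6$, let $F_e$ be a bounded chain from $e$ that includes it. Since $G$ is $mP_6$-free, an end of $e$ is heavy.

So we may assume that $G|U$ is $P_6$-free. By \eqref{layers}, every vertex of $U$ now lies in a bounded chain from every cross edge. For each color $i$, choose a cross edge $e_i$ in $V_i$. Then choose a bounded chain from each $e_i$ that includes $e_1,\dots,e_4$ and a maximum clique of $G|U$. The union $W$ of these four chains is a chain from each $e_i$. Let $F_e$ be a bounded chain from $e$ that includes $W$.

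Suppose that both ends of $e$ are light. Then the copies $W^1,\dots,W^m$ are pairwise anticomplete. They are connected, and no vertex of $U$ is complete to any of them. Choose $T\subseteq U$ minimal such that $\Gamma=G|(T\cup W^1\cup\dots\cup W^m)$ is connected. For $z\in T$, the graph $\Gamma\setminus\{z\}$ is disconnected and each of its components includes a copy of $W$. So $z$ is mixed on an edge in each of these components.

If $z,z'\in T$ are distinct, take such an edge for $z$ in a component that avoids $z'$, and one for $z'$ in a component that avoids $z$. With a path of $\Gamma$ from $z$ to $z'$, they form a path with at least six vertices. Hence $T=\{z\}$, and $z$ is mixed on every $W^a$.

Let $i=c(z)$. By (C), there is $a$ such that $z$ is anticomplete to the copy of $e_i$ in $W^a$. Order $W^a$ as a chain from this edge, and let $u$ be the first neighbor of $z$. Then $u$ is mixed on an edge that is anticomplete to $z$, which gives a path $w-v-u-z$. An edge of another copy on which $z$ is mixed extends it to a $P_6$, a contradiction.
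\end{proof}

Thus, in a regular instance, every set of at most six vertices of $U$ has an array in which each cross edge of the set has a heavy end. Below, ``heavy'' and ``light'' refer to such an array for the vertices being discussed.

\begin{lemma}\label{oneclass}
Let $M$ be a part of a regular instance with $M\cap Y\neq\emptyset$. Then $N(M)\subseteq X$, and all vertices of $N(M)$ have the same class.
\end{lemma}

\begin{proof}
Let $y\in M\cap Y$. Since $y$ is light, every vertex of $N(M)$ is heavy, and so lies in $X$. Two vertices $x,x'\in N(M)$ of different classes are adjacent, as otherwise $x-y-x'$ contradicts Lemma~\ref{mixed}.

Since the complement of $G|U$ is connected, $N[M]\ne U$. Since the instance is linked, there is an active edge $xw$ with $x\in N(M)$ and $w\notin N[M]$. Suppose that some $x'\in N(M)$ is not in the class of $x$. We apply Lemma~\ref{mixed} several times, each time to $y,x,x',w$ and at most one more vertex.

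If $w$ is heavy, then $w-x-y$ shows that $w$ is in the class of $x$. But then one of $w-x'-y$ and $x'-x-w$ gives a contradiction. So $w$ is light. It is adjacent to $x'$, as otherwise $x'-x-w$ gives a contradiction.

Let $M'$ be the part containing $w$, and let $u\in N(M)\cup N(M')$. Then $u$ is heavy, and one of $x,x'$, say $x^*$, is not in its class. If $u\in N(M)\setminus N(M')$, then $u-x^*-w$ gives a contradiction. If $u\in N(M')\setminus N(M)$, then one of $u-x^*-y$ and $u-w-x^*$ does. Hence $N(M)=N(M')$. So $M\cup M'$ is a module different from $U$, contrary to the maximality of $M$.
\end{proof}

Next we explain how to replace a part $M$ by a stable set. A set $A$ of colors is \emph{feasible} for $M$ if $M$ has a coloring with colors in $A$, and $A$ includes the list of no vertex in $N(M)$. Since $N(M)\neq\emptyset$, feasible sets have size at most three, and we can find them by Theorem~\ref{three}. A \emph{blocker} is a minimal set of colors that meets every feasible set. To \emph{replace} $M$ is to substitute for it a stable set of \emph{new} vertices, one for each blocker, with that blocker as its list.

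\begin{lemma}\label{replace}
Replacing any set of parts preserves colorability, and a coloring of the resulting graph yields a coloring of $G|U$ in polynomial time. Moreover, let $\Lambda$ be a blocker for $M$.
\begin{enumerate}[(a)]
\item If $i\in\Lambda$, then $M$ meets $V_i$.
\item Suppose that $N(M)\subseteq X_{12}\cup X_{34}$ and that $N(M)$ meets $X_{12}$. If $1\in\Lambda$ and $2\notin\Lambda$, then $M$ meets $V_1\setminus V_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a coloring of $G|U$, the set of colors on $M$ is feasible, so each new vertex can take a color from it. Conversely, the set of colors on the new vertices meets every blocker. Its complement thus includes no blocker, and so misses some feasible set. We color $M$ from that set.

Let $i\in\Lambda$. By minimality, some feasible $A$ has $A\cap\Lambda=\{i\}$. If (a) fails, then $A\setminus\{i\}$ is feasible and misses $\Lambda$. For (b), take $i=1$, and note that $2\notin A$. If (b) fails, we can change color $1$ to $2$ on $M$. Then $(A\setminus\{1\})\cup\{2\}$ is feasible and misses $\Lambda$.
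\end{proof}

\begin{theorem}\label{P6}
Under the assumptions of this section, a coloring of $(G,L)$ can be found in polynomial time.
\end{theorem}

\begin{proof}
It suffices to color $G|U$, and we may assume that $|U|\geq2$. If $U$ splits into two non-empty sets complete to each other, try each division of the colors between them and use Theorem~\ref{three}. Otherwise the parts are defined.

Suppose that no cross edge lies in $V_i$. Replace every part. By Lemma~\ref{replace}(a), the new vertices with $i$ in their list form a stable set, and we give them color $i$. The new graph is $H$-free, since no two vertices of $H$ have the same neighborhood. So Theorem~\ref{three} colors the rest.

We may therefore assume that the instance is regular. Obtain $G^*$ from $G|U$ by replacing every part that meets $Y$. The other vertices are \emph{old}, and they lie in $X$. By Lemma~\ref{oneclass}, the new vertices form a stable set, and the neighbors of each new vertex have a single class. An old vertex with list $A$ is \emph{inner} if its component in the graph of old vertices with list $A$ has a new neighbor. Otherwise it is \emph{outer}. Thus all neighbors of a new vertex are inner.

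\claim{inner}{If two inner vertices are joined by an active edge, then they have the same list.}

Otherwise their classes differ. Choose a counterexample and connecting paths of least total length. By Lemma~\ref{oneclass}, we obtain a path $y-x_1-\cdots-x_a-t_b-\cdots-t_1-y'$ in $G|U$, where $y,y'\in Y$, the $x_j$ are old vertices with one list, and the $t_j$ are old vertices with the other. All these lists pairwise meet, so $a+b\leq3$, and we may assume that $b=1$. Since $t_1y'$ is a cross edge, $t_1$ is heavy. With $x_0=y$, the path $t_1-x_a-x_{a-1}$ contradicts Lemma~\ref{mixed}. Thus \eqref{inner} holds.

\bigskip

We give each vertex that is not inner a variable with two values. For an outer vertex the value is its color. For a new vertex it is a \emph{side}, that is, one of the two sets in the class of its neighbors. Given the values and a set $A$ of two colors, let $J_A$ be the subgraph of $G^*$ induced on
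\begin{itemize}
\item the inner vertices with list $A$;
\item the new vertices with side $A$, with their lists intersected with $A$; and
\item the outer vertices with value in $A$, each with that value as its only color.
\end{itemize}
By \eqref{inner}, $G^*$ is colorable if and only if the values can be chosen so that every $J_A$ is colorable, and colorings of the graphs $J_A$ combine to a coloring of $G^*$.

\claim{two}{A minimal uncolorable induced subgraph $J$ of $J_A$ has at most two vertices that are not inner.}

Suppose that $J$ has at least three, and let $A=12$. By minimality, no list in $J$ is empty. Call a vertex \emph{forced} if its list in $J$ has size one; such a vertex is not inner. If $J$ is bipartite, then it is a path whose forced vertices are its two ends. Their colors are equal if $|V(J)|$ is even, and different otherwise. If $J$ is not bipartite, then it is an odd cycle. If this cycle has at least two forced vertices, then some arc between consecutive forced vertices is uncolorable, so by minimality there are exactly two and they are adjacent. In every case $J$ has an unforced vertex $z$ that is not inner. So $z$ is new, and its two neighbors $x,x'$ in $J$ are inner. It follows that $|V(J)|\geq5$.

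A path of $G^*$ with at least four vertices has at most one new vertex from each part. It therefore becomes a path of $G|U$ when each new vertex is exchanged for any vertex of its part. If $|V(J)|\geq6$, then $J$ contains a $P_6$ whose lists have a common color. By Lemma~\ref{replace}(a), so does $G|U$, a contradiction. Hence $|V(J)|=5$. Let $y\in Y$ belong to the part that gave rise to $z$. Note that an outer neighbor of $x$ or $x'$ in $J$ does not have list $12$, so its list has exactly one of the colors $1,2$.

Suppose that $J$ is a cycle $z-x-t-t'-x'-z$. Then $t$ and $t'$ are adjacent and not inner, so they are outer. Lemma~\ref{mixed}, applied to $t-x-y$ and $t'-x'-y$, shows that both are light. So they lie in the same part. That part also contains $x$, which is mixed on $tt'$, and then $y$, which is mixed on $xt$. This is impossible because $t$ is old.

So $J$ is a path $t-x-z-x'-t'$, and we may assume that $t$ is forced to $1$ and $t'$ to $2$. By Lemma~\ref{replace}, $G|U$ has a path $v_1-\cdots-v_5$ with $v_2=x$, $v_1\in V_1\setminus V_2$ and $v_2,\dots,v_5\in V_2$. If $H=P_6+rP_2$, let $v_0$ be a neighbor of $v_1$ with list $\{2\}$. It is anticomplete to $\{v_2,\dots,v_5\}$. Take an array for $y$ and all the $v_j$. In its restriction to $U$, the vertex $v_1$ is light, by Lemma~\ref{mixed} applied to $v_1-x-y$. All the other $v_j$ lie in $V_2$. Hence the first copy of the path formed by the $v_j$, together with the edges $v_2^av_3^a$ for $2\leq a\leq r+1$, induces $H$. This contradiction gives \eqref{two}.

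\bigskip

For each $A$, consider every choice of at most two variables and of values that put their vertices in $J_A$. If these vertices and the inner vertices with list $A$ together induce an uncolorable subgraph, forbid the choice by a clause. By \eqref{two}, the solutions of this 2-SAT formula are exactly the choices of values for which every $J_A$ is colorable. We solve it, color $G^*$, and apply Lemma~\ref{replace}.
\end{proof}

\section{Hubs and strings}\label{sec:hubs}

The remaining algorithm is for $H=P_5+P_3+rP_1$. Given $(G,L)$, write $R=V(G)\setminus(X_{12}\cup X_{34})$. Call $(G,L)$ \emph{cellular} if every component of $G|R$ is a clique with at most four vertices, and both $G|(R\cup X_{12})$ and $G|(R\cup X_{34})$ are $P_5$-free. The components of $G|R$ are the \emph{cells}. We first show how to color cellular pairs.

Let $A\in\{12,34\}$. We may assume that $G|X_A$ is bipartite. Let $R_A$ be the set of vertices of $R$ that do not have neighbors on both sides of a component of $G|X_A$. The vertices of $R\setminus R_A$ cannot take a color in $A$, and we delete these colors from their lists, keeping the sets $R,X_{12},X_{34}$ unchanged.

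A \emph{hub} is a component $E$ of $G|(X_A\cup R_A)$, for either choice of $A$. Its \emph{cliques} are its non-empty intersections with cells. A hub is \emph{large} if it has at least three cliques, and \emph{small} otherwise. Every active edge lies in a cell or a hub, and each cell meets at most one hub for each $A$.

\begin{lemma}\label{modes}
Let $E$ be a large hub, say with $A=12$. In polynomial time we can declare one clique of $E$ \emph{special} and the others \emph{ordinary}, and find a set of \emph{modes}, such that:
\begin{itemize}
\item the modes are a \emph{null} mode and one or two disjoint \emph{pairs} of further modes;
\item each ordinary clique has a pair, one mode of which \emph{offers} it color $1$ and the other color $2$, while the remaining modes offer it nothing;
\item each mode \emph{permits} some colorings of the special clique, and the null mode permits all that any mode permits; and
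\item a coloring of the cliques extends to $E$ if and only if it \emph{obeys} some mode. This means that the coloring of the special clique is permitted, and each ordinary clique uses a color of $A$ only if it is offered.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof ``component'' means a component of $G|(E\cap X_A)$. Two vertices of $E\cap R$ have an \emph{even tie} if they have neighbors on the same side of some component, and an \emph{odd tie} if they have neighbors on opposite sides. An even tie is \emph{violated} if its vertices have colors $1$ and $2$, and an odd tie is violated if they have the same color in $A$. A coloring of the cliques extends to $E$ if and only if it violates no tie.

Contracting each clique and each component gives a connected bipartite $P_5$-free graph. In it, a component $D$ of maximum degree is adjacent to every clique. For otherwise there is a path $D-K_1-D'-K_2$, and a neighbor of $D$ non-adjacent to $D'$ extends it to a $P_5$. Among the components adjacent to every clique, choose $D$ with $|D|\geq2$ if possible.

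All cliques but at most one are complete to some vertex of $D$. Indeed, given two exceptions, take a minimal path in $D$ with a neighbor in each. It extends by two vertices into each of them, and so $E$ contains a $P_5$. Let the special clique be the exception if there is one, and any clique otherwise. By the definition of $R_A$, the neighbors in $D$ of an ordinary clique all lie on one side. We call the clique and its vertices \emph{left} or \emph{right} accordingly.

\claim{single}{Every component $D'\ne D$ with an ordinary neighbor $k$ is a single vertex.}

Otherwise there is a path $x'-x-k-d$ with $x,x'\in D'$ and $d\in D$. Since it does not extend to a $P_5$, we have $D=\{d\}$, and every neighbor of $d$ in another clique is adjacent to $x$ or $x'$. So $D'$ is adjacent to every clique, contrary to the choice of $D$. Thus \eqref{single} holds.

\bigskip

Hence two left vertices have an even tie and no odd tie, and the same holds for two right vertices. A left vertex and a right vertex have an odd tie.

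\claim{uniform}{A vertex $w$ of the special clique has the same ties to all left vertices, and the same ties to all right vertices.}

This is clear for ties through $D$. Let $\{x\}\ne D$ be a component with an ordinary neighbor $k$, say a left one. Suppose first that right cliques exist. For a right vertex $k'$, a path from $k$ to $k'$ with interior in $D$ has at least four vertices, so $x$ is adjacent to $k'$. By symmetry, $x$ is complete to all ordinary cliques, and \eqref{uniform} follows.

Now suppose that all ordinary cliques are left, and that $w$ is adjacent to $x$. We may assume that $w$ has no even tie through $D$ to the left vertices. Let $k'$ lie in an ordinary clique not containing $k$. Then $k,k'$ have a common neighbor $d\in D$, because a path between them with interior in $D$ has an odd number of vertices, fewer than five. Since $w-x-k-d-k'$ is not a $P_5$, $x$ is adjacent to $k'$. Repeating this from $k'$ shows that $x$ is complete to all ordinary cliques. Thus \eqref{uniform} holds.

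\bigskip

Suppose that both kinds of ordinary clique exist, and that some component other than $D$ has an ordinary neighbor. As we saw, every left vertex then has both ties to every right vertex, so only one of the two kinds can use colors of $A$. We take one pair of modes offering $1$ or $2$ to all left cliques, and another offering $1$ or $2$ to all right cliques.

In all other cases we take a single pair. One of its modes offers $1$ to the left cliques and $2$ to the right cliques, and the other does the reverse. If both kinds exist, then all their ties are through $D$, so a left vertex of color $1$ restricts the special clique exactly as a right vertex of color $2$ does, and likewise with the colors exchanged.

A mode permits a coloring of the special clique if it violates no tie inside that clique, and no tie to an ordinary vertex carrying its offered color. By \eqref{uniform} and the ties among ordinary vertices, these modes have the required properties.
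\end{proof}

\begin{lemma}\label{cellular}
In polynomial time we can color a cellular pair or decide that it is not colorable.
\end{lemma}

\begin{proof}
Form a multigraph on the cells, with an edge for each small hub that meets two cells. Its components are paths and cycles, and we call them \emph{strings}. An \emph{end} of a string is a clique of a large hub that lies in one of its cells. A string has at most two ends. An assignment of a mode to each end is \emph{suitable} if the string and the small hubs it meets have a coloring that obeys these modes at the ends. Each cell has at most $24$ colorings, so the suitable assignments can be found by dynamic programming along the string. Our task is to find a \emph{solution}: a mode for each large hub such that every string gets a suitable assignment.

A \emph{demand} of a large hub is one of its pairs, or a set consisting of one non-null mode. For each demand $\delta$ we take a variable $v_\delta$, meaning that the mode of the hub lies in $\delta$. Let $\Phi$ be the 2-SAT formula with the following clauses.
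\begin{itemize}
\item For disjoint demands $\delta,\delta'$ of one hub, the clause $\neg v_\delta\vee\neg v_{\delta'}$.
\item For each string, every clause that has at most one literal for each end, taken from the hub of that end, and is satisfied by all suitable assignments.
\end{itemize}
Every solution satisfies $\Phi$, so we may assume that we have a satisfying assignment. The true demands of a hub $E$ are nested. Let $\delta_E$ be the smallest one, or the set consisting of the null mode if there is none.

\claim{ends}{Choose for each ordinary end of a string a mode from the set $\delta_E$ of its hub. Then the same can be done for the special ends so that the resulting assignment is suitable.}

We form a clause all of whose literals are false. Consider an ordinary end with chosen mode $\mu$. The modes that offer it a color not offered by $\mu$ form a demand $\delta$. Since $\mu\notin\delta$, the literal $v_\delta$ is false, and we take it. At a special end in $E$ we take $\neg v_{\delta_E}$ if $\delta_E$ is a demand, and no literal otherwise. This clause is not in $\Phi$, so some suitable assignment falsifies it. At an ordinary end, that assignment offers no more than $\mu$ does, and we may change its mode to $\mu$. At a special end, its mode lies in $\delta_E$ if $\delta_E$ is a demand, and otherwise we may change it to the null mode. Thus \eqref{ends} holds.

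\bigskip

We try to choose the mode of each $E$ from $\delta_E$. By \eqref{ends}, strings without special ends impose no condition. Each large hub has just one special clique, so strings without ordinary ends can be satisfied independently. For a string with a special end in $E$ and an ordinary end in $E'$, draw an arc from $E$ to $E'$; possibly $E=E'$. Once a mode is chosen for $E'$, \eqref{ends} gives a suitable one for $E$. Every out-degree is at most one, so it suffices to choose modes on each directed cycle.

Suppose that for some arc $EE'$ of the cycle, one mode of $\delta_E$ is suitable with every mode of $\delta_{E'}$. We choose it and go backwards around the cycle. Otherwise, on every arc $EE'$ of the cycle, $\delta_E$ and $\delta_{E'}$ are pairs and suitability is a bijection between them. If the composition of these bijections around the cycle has a fixed point, we use it.

Suppose that it has none. On an arc $EE'$, the two modes of $\delta_{E'}$ make different offers to the ordinary end, so the modes outside $\delta_{E'}$ offer it nothing. A mode of $\delta_E$ suitable with one of those would be suitable with both modes of $\delta_{E'}$, and there is no such mode. Hence a solution with a mode in $\delta_E$ would follow the bijections around the cycle, which is impossible. So we add the clause $\neg v_{\delta_E}$ to $\Phi$ and start again. This happens at most once for each variable.
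\end{proof}

\begin{theorem}\label{P5P3}
If $H=P_5+P_3+rP_1$, $h\geq17$ and $m\geq r+5$, then every linked $(h,m)$-generic instance can be colored in polynomial time.
\end{theorem}

\begin{proof}
By 2-SAT and Theorem~\ref{P5}, we may assume that there is $y\in Y$ and that $G|U$ contains a $P_5$, say $P$. If $y$ is complete to $U\setminus\{y\}$, try each color for $y$ and use Theorem~\ref{three}. So we may assume that $G|U$ has a path $y-x_1-x_2$. The graph $G|U$ is $(P_5+P_3)$-free. Otherwise take an array for $y$ and a $P_5+P_3$; the first copy of the latter and $y^2,\dots,y^{r+1}$ induce $H$.

\claim{class}{For some class $\alpha$, deleting the vertices of class $\alpha$ from $G|U$ leaves a $P_3$-free graph.}

Otherwise choose, for each of the three classes $\alpha$, a $P_3$ in $G|U$ that avoids it, say $Q_\alpha$. Take an array for the union of these paths, $P$ and $\{y,x_1,x_2\}$. If $x_1,x_2$ are light, then the first copy of $P$ and $y^2-x_1^2-x_2^2$ form $P_5+P_3$. So let $j$ be least with $x_j$ heavy. Let $\alpha$ be its class and let $s$ be an apex for it. Then $y^2-\cdots-x_j^2-s-x_j^3-\cdots-y^3$ is a path with at least five vertices. Each of them is a copy of a vertex that is light or of class $\alpha$. So this path is anticomplete to the fourth copy of $Q_\alpha$, a contradiction. Thus \eqref{class} holds.

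\bigskip

We may assume that $\alpha=\{12,34\}$. Let $R=U\setminus(X_{12}\cup X_{34})$. The components of $G|R$ are cliques, so $G|R$ has maximum degree at most three. Suppose that $G|(R\cup X_{12})$ contains a $P_5$, and take an array for it. An edge between two copies would join copies of two vertices of $R$. Such copies lie in $R$, so by (A) some vertex would have degree at least $m-1$ in $G|R$. Hence there is no such edge, and $G|U$ contains $2P_5$, a contradiction. The same holds for $R\cup X_{34}$. So $(G|U,L)$ is cellular, and Lemma~\ref{cellular} applies.
\end{proof}

\section{Wires}\label{sec:wires}

We prove Theorem~\ref{hard} by two reductions from satisfiability with a common frame. Colors are read modulo $4$. Each variable is a vertex with list $12$, and it is true when it has color $2$. There are also vertices $s_1,\dots,s_4$ with $L(s_i)=\{i\}$.

A \emph{wire} from a vertex $u$ at color $i$ to a variable $v$ is a new path $w_1-\cdots-w_n$ with $4\leq n\leq7$, together with the edges $uw_1$ and $w_nv$. Its lists are $L(w_j)=\{a_{j-1},a_j\}$. For a \emph{positive} wire, $a_j=i+j$ and $n$ is chosen so that $a_n=1$. For a \emph{negative} wire, $a_j=i-j$ and $a_n=2$. If $u$ has color $i$, then each $w_j$ must have color $a_j$. This is possible exactly when $v$ is true, for a positive wire, or false, for a negative wire. If $u$ has another color, then we can give each $w_j$ color $a_{j-1}$ whatever the color of $v$, because $a_{n-1}\in\{3,4\}$.

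A clause has three literals, not necessarily distinct. It is represented by a vertex with a list of size three, and a wire at each of these colors to one of its literals, with the sign of that literal. Thus $Y$ is the set of clause vertices, and the pair is colorable if and only if the formula is satisfiable.

The lists of size two that occur are $12,23,34,14$, and below $A$ and $B$ range over these. We make $X_{12}$ complete to $X_{34}$, make $X_{23}$ complete to $X_{14}$, and join each $s_i$ to every vertex outside $V_i$. Call the resulting graph $G$. The added edges are inactive, and the clique $\{s_1,\dots,s_4\}$ enforces the lists. So $G$ is $4$-colorable if and only if the formula is satisfiable.

\begin{lemma}\label{frame}
Let $q\geq3$, and assume that:
\begin{enumerate}[(a)]
\item $G|V_i$ is $P_5$-free for all $i$, and $G|(Y\cup X_A\cup X_B)$ is $P_5$-free whenever $A\cap B\neq\emptyset$;
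\item $G|(Y\cup X_A)$ is $P_q$-free for all $A$; and
\item $G|V_i$ is $P_3$-free whenever $Y\not\subseteq V_i$.
\end{enumerate}
Let $P$ be a $P_5$ in $G$ and let $Q$ be a $P_q$ anticomplete to it. Then one of $P,Q$ lies in $Y\cup X_{12}\cup X_{34}$, the other lies in $Y\cup X_{23}\cup X_{14}$, and $P\cup Q$ meets all four sets $X_A$.
\end{lemma}

\begin{proof}
If $s_i\in Q$, then $P\subseteq V_i$, contrary to (a). Suppose that $s_i\in P$. Then $Q\subseteq V_i\setminus\{s_i\}$, so $Y\subseteq V_i$ by (c). By (b), $Q$ has a vertex with list $\{i-1,i\}$ and one with list $\{i,i+1\}$. Every vertex outside $V_i$ is adjacent to one of these two, so again $P\subseteq V_i$. Hence neither path contains any $s_i$.

By (a), $P$ has two vertices with complementary lists, and so $Q$ avoids their class. By (b), $Q$ has vertices with both lists of the other class, and so $P$ avoids that class.
\end{proof}

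To check the hypotheses, note that any three consecutive vertices of a wire include two with complementary lists, and so do $w_{n-1},w_n,v$. Suppose that $A\cap B\ne\emptyset$. Then a component of $G|(Y\cup X_A\cup X_B)$ that contains a clause vertex has no other vertices except among the first two of each of its wires. Every other component has at most two vertices or is a star centered at a variable.

\begin{proof}[Proof of Theorem~\ref{hard}]
For the first statement we use formulas in which the three literals of each clause have the same sign. Their satisfiability is $NP$-complete \cite{schaefer}. Every clause vertex gets the list $123$. The first two lists on its three wires are
\[ (12,23),\ (23,34),\ (34,14)\qquad\text{or}\qquad(14,34),\ (12,14),\ (23,12). \]
In each case the three first lists are distinct, and so are the three unordered pairs. Hence the component of a clause vertex described above has at most four vertices, and (a) holds. The graphs $G|(Y\cup X_A)$ and $G|V_4$ have maximum degree at most one. So (b) and (c) hold with $q=3$.

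By Lemma~\ref{frame}, a vertex anticomplete to a $P_5+P_3$ lies in $Y$. Since $Y$ is stable, $G$ is $(P_5+P_3+P_2)$-free. Suppose that $G$ contains $P_6+P_3$. Applying the lemma to both five-vertex subpaths shows that the $P_6$ lies in $Y\cup X_A\cup X_B$, with $A,B$ complementary. In this graph the neighbors of each clause vertex form a clique. So the interior of the $P_6$ is a $P_4$ in the complete bipartite graph $G|(X_A\cup X_B)$, which is impossible.

For the second statement we use formulas in which every clause has both a positive and a negative literal, one variable $T$ must be true, and one variable $F$ must be false. This problem is $NP$-complete, because with a new variable $z$ we can replace
\begin{align*}
a\vee b\vee c\quad&\text{by}\quad(a\vee b\vee\neg z)\wedge(z\vee c\vee\neg T),\\
\neg a\vee\neg b\vee\neg c\quad&\text{by}\quad(\neg a\vee\neg b\vee z)\wedge(\neg z\vee\neg c\vee F).
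\end{align*}
Each clause vertex gets a positive wire at color $1$ and a negative wire at color $2$. If its third literal is positive, it gets the list $123$ and a positive wire at color $3$. Otherwise it gets the list $124$ and a negative wire at color $4$. We enforce the two constants by a positive wire from $s_3$ at color $3$ to $T$, and a negative wire from $s_4$ at color $4$ to $F$.

The first two lists on the wires of a clause are now
\[ (12,23),\ (12,14),\ (34,14)\qquad\text{or}\qquad(12,23),\ (12,14),\ (34,23). \]
Again the component of a clause vertex has at most four vertices. The graphs $G|V_3$ and $G|V_4$ have maximum degree at most one, and every component of $G|(Y\cup X_A)$ has at most three vertices. So (a), (b) and (c) hold with $q=4$. But $G|(Y\cup X_{23}\cup X_{14})$ consists of a complete bipartite graph and isolated vertices, and so is $P_4$-free. By Lemma~\ref{frame}, $G$ is $(P_5+P_4)$-free.
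\end{proof}

\section{The complete classification}\label{sec:complete}

We begin by assembling the algorithms.

\begin{proof}[Proof of Theorem~\ref{algorithms}]
Update $(G,L)$. If a list is empty or $G$ contains $K_5$, there is no coloring. Otherwise we have an instance, and it is witnessed if all the original lists had size $1$ or $4$. Choose $h$, and then $m$, sufficiently large. Theorems~\ref{shallow}, \ref{P6} and~\ref{P5P3} give the algorithm required by Theorem~\ref{generic}, where for $H=P_6+rP_2$ we use the version for witnessed instances.
\end{proof}

The two main theorems now follow by inspecting $H$.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{mainlist}]
The polynomial cases follow from Theorem~\ref{algorithms}. All three problems are in $NP$, and \textsc{$4$-coloring} is a special case of the other two. By Theorems~\ref{forest}, \ref{oldhard} and~\ref{hard}, we may therefore assume that $H$ is a linear forest that contains none of
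\[ P_7,\qquad P_6+P_3,\qquad P_5+P_4,\qquad P_5+P_3+P_2. \]
Let $P_t$ be a largest component of $H$, so $t\leq6$. If $t\leq4$, then $H$ is an induced subgraph of some $rP_4$.

Suppose that $t=5$. Then every other component has at most three vertices. If one of them has three, then $H=P_5+P_3+rP_1$ for some $r\geq0$. Otherwise $H$ is an induced subgraph of some $P_5+rP_2$, and hence of $P_6+rP_2$.

Finally, if $t=6$, then $H$ is an induced subgraph of some $P_6+rP_2$. This is a polynomial case of Theorem~\ref{main}, while \textsc{$4$-list coloring} is $NP$-complete by Theorem~\ref{oldhard}.
\end{proof}

\end{document}
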